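# The Crow instability for the three-dimensional Euler equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that translating pairs of counter-rotating vortex tubes are unstable to long axial waves in the incompressible Euler equations. The result covers all pairs of Morse index one, including the Lamb–Chaplygin dipole, and all sufficiently thin pairs with a monotone Lipschitz profile. For thin pairs we derive Crow's long-wave growth law. For smooth thin pairs we prove nonlinear instability in the energy norm.

## 1. Introduction

### Previous results

Crow [8] predicted in 1970 that two antiparallel vortex tubes are unstable to long, mirror-symmetric bending waves. He replaced the tubes by filaments and cut off the Biot–Savart integral. Filament models such as that of Klein, Majda and Damodaran [18] have since been studied rigorously [3] and derived from the Gross–Pitaevskii equation [17]. Their general justification for the Euler equations is open [15]. They do not apply to thick cores, where the instability is known numerically; see Billant, Brancher and Chomaz [4] for the Lamb–Chaplygin dipole.

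The closest theorems for the Euler equations are of three kinds.

- In two dimensions, many pairs are orbitally stable [5, 1, 2]. See [23] for the linearized planar dynamics of the Lamb–Chaplygin dipole.
- In three dimensions, a large class of single vortex columns is spectrally stable (Gallay and Smets [12]).
- Short-wave criteria [11, 19] give growth of the linearized semigroup near hyperbolic stagnation points. They detect essential spectrum and do not give long-wave eigenmodes.

To my knowledge, the Crow instability has not previously been proved from the Euler equations for any vortex pair.

### Results

Write $\mathbf x=(x,y)$, $\Pi=\{y>0\}$, $v^\perp=(v_2,-v_1)$ and $G\sigma=-\frac1{2\pi}\log|\cdot|*\sigma$. "Even" and "odd" refer to the variable $y$.

A **vortex pair** of speed $c>0$ is a nonzero, continuous, compactly supported, odd function $\omega$ such that
$$\omega=f(\Psi)\ \text{ in }\Pi,\qquad \Psi=\psi-cy,\qquad \psi=G\omega .$$
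Here $f$ is Lipschitz, nondecreasing and zero on $(-\infty,0]$. (Only its values up to $\max_\Pi\Psi$ matter.) With $U=\nabla^\perp\Psi$, the field $(U,0)$ is a steady Euler flow on $\mathbb R^3$ in the co-moving frame. The **Morse index** of the pair is the negative index of
$$\ell(\chi)=\int_\Pi|\nabla\chi|^2-f'(\Psi)\chi^2\qquad\text{on }\dot H^1_0(\Pi).$$
It is always at least one (Section 5).

A **growing mode** is a nonzero solution $e^{\lambda t+ikz}u(\mathbf x)$ of the linearized Euler equations with $\operatorname{Re}\lambda>0$. Precisely, $u=(v,u_3)\in H^1(\mathbb R^2)^2\times L^2(\mathbb R^2)$ and, for some $Q\in H^1$,
$$(\lambda+U\cdot\nabla)v+v\cdot\nabla U+\nabla Q=0,\quad(\lambda+U\cdot\nabla)u_3+ikQ=0,\quad\operatorname{div}v+iku_3=0.\tag{1.1}$$
Our modes are mirror-symmetric in $y$, and their vorticity is supported in $\operatorname{supp}\omega$.

**Theorem 1.** For every vortex pair of Morse index one there are $s_*,k_0>0$ such that each $k\in(0,k_0)$ carries a growing mode, with $\lambda(k)/k\to s_*$ as $k\to0$.

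No smallness or nondegeneracy is assumed. Solutions obtained by minimizing a $C^2$ functional of $\psi$ under one constraint have Morse index one. Examples are the least-energy solutions for $f(t)=(t-t_0)_+^p$, $p>1$ [27, 26].

**Theorem 2.** In the two cases below, the conclusion of Theorem 1 holds with $\lambda(k)$ real, $u\in H^1$, and
$$u=(\partial_xU,0)+O(k)\quad\text{in }L^2.\tag{1.2}$$
Thus the mode bends the pair.

(a) The Lamb–Chaplygin dipole. Here $s_*^2\ge\frac{\sqrt3-1}{4}c^2$.

(b) Any pair whose vorticity in $\Pi$ is supported in the disc of radius $a$ about $(0,b/2)$, where $a^2\operatorname{Lip}f\le\Lambda$ and $b/a$ is large in terms of $\Lambda$. Here, with $\Gamma=\int_\Pi\omega$,
$$s_*=(1+o(1))\,\frac{\Gamma}{2\pi b}\sqrt{\log(b/a)}\qquad\text{as }b/a\to\infty,\ \Lambda\text{ fixed}.\tag{1.3}$$

To leading order, (1.3) is the slope at $k=0$ of Crow's dispersion relation.

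**Theorem 3.** Take a pair as in Theorem 2(b) with $f\in C^\infty$, and let $L>2\pi/k_0$. There are $\varepsilon_0,C>0$ and a divergence-free $u^0\in H^\infty(\mathbb R^2\times\mathbb R/L\mathbb Z)$ with the following property. For all small $\delta>0$, the Euler solution with data $(U,0)+\delta u^0$ stays smooth until a time $T_\delta\le C|\log\delta|$ at which its $L^2$ distance from every $z$-independent field is at least $\varepsilon_0$.

Such pairs exist. Let $f_0$ be bounded, nondecreasing, zero on $(-\infty,0]$ and positive elsewhere. Cao, Lai and Zhan [6, Theorem 1.1] construct pairs with $f=\varepsilon^{-2}f_0(\cdot-\mu_\varepsilon)$, $a=O(\varepsilon)$ and $b$ fixed. Take $f_0$ smooth and Lipschitz.

We do not estimate $k_0$ or locate the most unstable wavelength, and vortex patches are not covered.

### Method

Haragus and Wahlén [16] prove transverse instability by treating the squared transverse wavenumber as the eigenvalue and the growth rate as a small perturbation. A simple real eigenvalue at $\lambda=0$ then persists and stays real. (See also Rousset and Tzvetkov [24].)

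Here the neutral wavenumber is $k=0$, and $\lambda=0$ lies in the continuous spectrum. We therefore take $k^2/\lambda^2$ as the eigenvalue. After the translation mode and the conservation of impulse are factored out exactly, the limit $\lambda\to0$ is a compact self-adjoint eigenvalue problem. Dilation symmetry supplies a positive eigenvalue.

We also use Arnold's energy form, Z. Lin's limit from transport resolvents to streamline averages [21], a nodal count in the spirit of C.-S. Lin [20], and Grenier's scheme [14].

## 2. An instability criterion

Integrals are over $\mathbb R^2$ unless stated otherwise. By elliptic regularity, $\omega$ is Lipschitz, $\Psi\in C^{2,1/2}_{\rm loc}$, $U$ and $\nabla U$ are bounded, and $\nabla\psi\in L^2$. Put
$$S=\{\omega\ne0\},\quad g=f'(\Psi(x,|y|))1_S,\quad F=\int_0^{\Psi(x,|y|)}f,\quad I(\sigma)=\int y\sigma,\quad P=I(\omega)>0 .$$
Then $\nabla\omega=g\nabla\Psi$ and $\nabla F=\omega\nabla\Psi$.

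The function $\sigma_0=\mathbf x\cdot\nabla\omega$ satisfies $G\sigma_0=\mathbf x\cdot\nabla\psi-2\psi$. Computing $\int\psi\sigma_0$ once by parts and once as $\int\omega G\sigma_0$ gives $\int\omega\,\mathbf x\cdot\nabla\psi=0$. Hence
$$\int\psi\sigma_0=-2\int\omega\psi,\qquad 2\int F=cP,\qquad I(\sigma_0)=-3P.\tag{2.1}$$

The flow $X_t$ of $U$ preserves area and $S$. So $T=U\cdot\nabla$ is skew-adjoint on $L^2(S)$, and its domain contains $H^1(S)$. We extend functions on $S$ by zero. For $h\in D(T)$ we then have $\operatorname{div}(hU)=Th$ in $\mathcal D'(\mathbb R^2)$.

Let $A=A_0$ be the orthogonal projection onto $\ker T$, and let $A_\lambda=\lambda(\lambda+T)^{-1}$ for $\operatorname{Re}\lambda>0$. These operators preserve parity and commute with multiplication by $\omega$, $g$ and $1_\Pi$. Also
$$A(\nabla^\perp h\cdot\nabla\Psi)=-ATh=0\quad\text{for }h\in H^1(S);\qquad\text{in particular }A\Psi_x=A\Psi_y=0.\tag{2.2}$$

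Let $Z$ be the Hilbert space of real odd $\sigma$ that vanish where $g=0$ and satisfy $\|\sigma\|_Z^2=\int\sigma^2/g<\infty$. Put
$$Z_0=\{\sigma\in Z:A\sigma=0\},\qquad q(\sigma,\sigma')=\int\frac{\sigma\sigma'}g-\int\sigma G\sigma' .$$
Elements of $Z_0$ satisfy $\int_\Pi h(\Psi)\sigma=0$ for all continuous $h$. The translation mode $\omega_x=g\Psi_x$ lies in $Z_0$, and $q(\omega_x,\cdot)=0$. Consider the planar stability condition

**(S)** $q(\sigma)>0$ for all $\sigma\in Z_0\setminus\mathbb R\omega_x$ with $I(\sigma)=0$.

The form $q$ is a compact perturbation of the inner product. So (S) makes it coercive on $Z_0\cap\ker I$ modulo $\omega_x$. The functional $I$ is nonzero on $\operatorname{sgn}(y)\omega_y\in Z_0$. Thus, under (S), we may define
$$\kappa=-\min\{q(\sigma):\sigma\in Z_0,\ I(\sigma)=1\}.$$
Formally, $\kappa=dc/dP$ along pairs with the same vorticity distribution.

**Proposition 4.** If (S) holds and $\kappa<c/P$, then the conclusion of Theorem 1 holds.

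We prove this in Sections 3 and 4, using the following lemma.

**Lemma 5.** Assume (S). Let $\rho=A\rho\in L^2(S)$ be odd and let $p$ be a scalar. There is a unique pair $(\zeta,\beta)$, with $\zeta\in L^2(S)$ odd and $\beta$ scalar, such that
$$\chi=G\zeta-\beta y,\qquad\zeta=g(1-A)\chi+\rho,\qquad I(\zeta)=p,\qquad\int\omega_x\chi=0.\tag{2.3}$$
It depends boundedly on $(\rho,p)$. For real data, $\sigma=\zeta-\rho$ minimizes $q(\sigma)-2\int\sigma G\rho$ on $\{\sigma\in Z_0:I(\sigma)=p-I(\rho)\}$.

*Proof.* It suffices to treat real data. The first two equations say that $\sigma\in Z_0$ and
$$q(\sigma,\sigma')=\int\sigma'G\rho-\beta I(\sigma')\quad\text{for all }\sigma'\in Z_0 .$$
This is the Lagrange condition for the minimization. By (2.2), $\int\omega_xG\rho=\int\Psi_x\rho=0$. Coercivity therefore determines $\sigma$ modulo $\omega_x$, and then $\beta$. The last equation fixes the multiple of $\omega_x$, since $\int\omega_xG\omega_x>0$. ∎

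## 3. An exact reduction

Call a planar vector field *symmetric* if its first component is even and its second is odd. Fix an open disc $B\supset\overline S$ centred at $0$, and let
$$\mathcal X=H^1_{\rm odd}(B)\times H^1_{\rm sym}(B)\times\mathbb C .$$
Let $k\ge0$, $\operatorname{Re}s>0$ and $\lambda=sk$. For $(\chi,w,\beta)\in\mathcal X$ define
$$\begin{gathered}n=A_\lambda(\chi+w\cdot\nabla\Psi),\qquad\theta=A_\lambda\operatorname{div}w,\qquad\zeta=g(\chi-n)-\omega\theta,\\ M=-\nabla(\omega n)+(gn+\omega\theta)\nabla\Psi+\lambda\omega w^\perp,\qquad N=M-\beta\omega e_2 .\end{gathered}\tag{3.1}$$
The fields $M,N\in H^{-1}(\mathbb R^2)$ are symmetric and supported in $\overline S$.

We have $\operatorname{curl}(h\nabla\Psi)=Th$, $\operatorname{curl}(\omega w^\perp)=-\operatorname{div}(\omega w)$ and $TA_\lambda=\lambda(1-A_\lambda)$. These give
$$\operatorname{curl}M=\lambda\zeta,\qquad U\cdot M=\lambda\omega(n-\chi).\tag{3.2}$$
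Testing the first identity with $y$ shows that $\int N=\int M=\lambda I(\zeta)e_1$. We can also integrate $M_1$ directly, using $gn+\omega\theta=g\chi-\zeta$. Comparing the two results gives the impulse identity
$$\int\omega_x(\chi-G\zeta)=\lambda\Big(I(\zeta)-\int\omega w_2\Big).\tag{3.3}$$

Let $W_k$ be the Fourier multiplier with symbol $\dfrac{\xi\otimes\xi}{|\xi|^2(|\xi|^2+k^2)}$. Let $\mathcal Ph=h-\psi_x\int\omega_xh\big/\int\omega_x\psi_x$. Define
$$K(k,s)(\chi,w,\beta)=\Big(\mathcal P(G\zeta-\beta y),\ \ s^{-2}W_kN,\ \ \beta+I(\zeta)-\int\omega w_2\Big).$$

**Lemma 6.** The operator $K(k,s)$ is compact on $\mathcal X$ and holomorphic in $s$. As $k\downarrow0$, it converges in norm to $K(0,s)$, locally uniformly in $s$.

*Proof.* For $s$ in a compact set and $t$ real, $|\lambda/(\lambda+it)|\le C\min(1,k/|t|)$. By the spectral theorem, $A_\lambda$ and $A_\lambda^*$ converge strongly to $A$, uniformly in $s$. Composing with a compact operator on either side turns this into norm convergence.

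The embeddings $H^1(B)\to L^2(S)$ and $L^2(S)\to H^{-1}(\mathbb R^2)$ are compact. Use the first for $n$ and the second for the terms containing $\theta$. It follows that $\zeta$ and $N$, as operators from $\mathcal X$ to $H^{-1}$, are compact and converge in norm. On distributions supported in $\overline S$, the maps $G:H^{-1}\to H^1(B)$ and $I$ are bounded. This handles the first and third components.

For the second, fix an even $\eta\in C_c^\infty(B)$ with integral one, and write $N=N^\circ+\lambda I(\zeta)\eta e_1$. Then $\int N^\circ=0$, so
$$|\widehat{N^\circ}(\xi)|\le C|\xi|\,\|N^\circ\|_{H^{-1}}\quad\text{for }|\xi|\le1.\tag{3.4}$$
Thus $W_0N^\circ$ is well defined and depends boundedly on $N^\circ$ in $H^1(B)$. For $\|N^\circ\|_{H^{-1}}\le1$, the low-frequency part of $(W_k-W_0)N^\circ$ is bounded in $C^1$ by
$$C\int_{|\xi|<1}\frac{k^2\,d\xi}{|\xi|(|\xi|^2+k^2)}=O(k).$$
The high-frequency part is $O(k^2)$ in $H^1$. Finally, $\|\lambda W_k(\eta e_1)\|_{H^1(B)}=O(k|\log k|)$. ∎

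At a fixed point of $K(k,s)$ with $k\ge0$, the third equation and (3.3) give $\int\omega_x(\chi-G\zeta)=0$. Since $I(\omega_x)=0$, the projection $\mathcal P$ has no effect, and
$$\chi=G\zeta-\beta y,\qquad\int\omega_x\chi=0,\qquad I(\zeta)=\int\omega w_2.\tag{3.5}$$

**Lemma 7.** For $k>0$, a nonzero fixed point of $K(k,s)$ yields a growing mode with $\lambda=sk$.

*Proof.* Extend $w$ to $\mathbb R^2$ as $s^{-2}W_kN\in H^1$. Put
$$m=N/\lambda,\qquad\phi=(k^2-\Delta)^{-1}\operatorname{div}m\in L^2,\qquad v=m+\nabla\phi,\qquad u_3=ik\phi .$$
Then $\operatorname{div}v+iku_3=0$ and $\operatorname{curl}m=\zeta-\beta\omega_x/\lambda$. Taking Fourier transforms,
$$v=\nabla^\perp G\operatorname{curl}m+k^2W_km=\nabla^\perp G\zeta-\frac\beta\lambda\partial_xU+\lambda w\in H^1.\tag{3.6}$$

By (3.2), $U\cdot m=\omega(n-\chi)+\beta\omega\Psi_x/\lambda\in L^2$. Using (3.1), (3.5) and $\Psi_x\nabla\omega=\omega_x\nabla\Psi$, we find
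$$\lambda m+\nabla(U\cdot m)+(\operatorname{curl}m)\nabla\Psi=\omega\Big(-\nabla\chi-\beta e_2+\frac\beta\lambda\nabla\Psi_x+\lambda w^\perp\Big)=\omega v^\perp .$$
Combine this with the identity
$$U\cdot\nabla v+v\cdot\nabla U=\nabla(U\cdot v)+(\operatorname{curl}v)\nabla\Psi-\omega v^\perp .$$
We obtain (1.1) with $Q=-(\lambda+U\cdot\nabla)\phi$. Here $Q=-\lambda\phi-U\cdot v+U\cdot m\in L^2$, and $\nabla Q\in L^2$ by (1.1).

If $u=0$, then $N=0$, so $w=0$ and $\zeta=\beta\omega_x/\lambda$. The condition $\int\omega_x\chi=0$ then forces $\beta=0$, and hence $\chi=0$. ∎

## 4. The limit problem

Assume (S) and let $k=0$. By (3.2), $M=-\nabla\Phi$ for an even function $\Phi$ compactly supported in $B$. By (3.4), $\|\Phi\|_{L^2}\le C\|M\|_{H^{-1}}$. Taking Fourier transforms,
$$\operatorname{div}W_0N=\Phi-\beta\psi_y,\qquad\int\omega\,(W_0N)_2=\int\psi_y\operatorname{div}W_0N.\tag{4.1}$$

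We now define an operator $\mathcal H$ on even functions $d\in L^2(\mathbb R^2)$. Choose $w\in H^1_{\rm sym}(B)$ with $\operatorname{div}w=d$ in $B$, for instance $w=-\nabla G(1_Bd)$. Set
$$\nu=A(w\cdot\nabla\Psi),\qquad\theta=Ad,\qquad\rho=-g\nu-\omega\theta=-A\operatorname{div}(\omega w),\qquad p=\int\psi_yd .$$
Divergence-free fields on a convex set have stream functions. So, by (2.2), $\nu$ can be computed from any $H^1$ field with divergence $d$ on a disc containing $S$. Likewise, $\nu|_\Pi$ can be computed on a disc containing $S\cap\Pi$.

Let $(\zeta,\beta,\chi)$ solve (2.3). Then (3.1) returns the same $\zeta$, with $n=A\chi+\nu$. Define
$$\mathcal Hd=\Phi-\beta\psi_y .$$

**Lemma 8.** The operator $\mathcal H$ is compact and self-adjoint. The fixed points of $K(0,s)$ correspond bijectively to the solutions of $\mathcal Hd=s^2d$. For real $d$, with $\sigma=\zeta-\rho$,
$$\langle\mathcal Hd,d\rangle=q(\sigma)-2\int\sigma G\rho-R(d),\qquad R(d)=\int\rho G\rho-\int(g\nu^2+2\omega\nu\theta).\tag{4.2}$$

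*Proof.* Compactness follows from that of $M$, shown in Lemma 6.

Given a fixed point, put $d=s^{-2}\operatorname{div}W_0N$. By (3.5) and (4.1), the system (2.3) holds, so $\mathcal Hd=s^2d$. The function $d$ determines $W_0N$, and hence the fixed point. Conversely, let $\mathcal Hd=s^2d$. Then $s^{-2}W_0N$ has divergence $d$, so it may serve as $w$ in the construction. This gives a fixed point.

For real $d$ and $d'$, with primes marking the quantities attached to $d'$,
$$\int\Phi d'=\langle M,w'\rangle=\int\omega n\theta'+(gn+\omega\theta)\nu'=-\int\chi\rho'+\int(g\nu\nu'+\omega\nu\theta'+\omega\theta\nu').$$
By (2.3), $\int\chi\rho'=\int\zeta G\zeta'-\beta p'-\int\sigma\sigma'/g$. Therefore
$$\langle\mathcal Hd,d'\rangle=\int\frac{\sigma\sigma'}g-\int\zeta G\zeta'+\int(g\nu\nu'+\omega\nu\theta'+\omega\theta\nu').$$
This expression is symmetric, and it gives (4.2). ∎

**Proof of Proposition 4.** Let $O\supset S$ be a disc centred at $0$. Since $P\ne0$, the function $\psi_y$ does not vanish identically outside $O$. Choose real even $d_1,d_2\in L^2$ with
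$$d_1=2\text{ on }O,\quad\int\psi_yd_1=P,\qquad\qquad d_2=0\text{ on }O,\quad\int\psi_yd_2=1 .$$

For $d_2$ we have $\nu=\theta=\rho=0$, so (4.2) equals $-\kappa$.

For $d_1$ take $w=\mathbf x$. By (2.1), the first three equations of (2.3) are solved by
$$\zeta=-\sigma_0-2\omega,\qquad\beta=-c,\qquad\chi=-\mathbf x\cdot\nabla\Psi .$$
The fourth is met by adding a multiple of $(\omega_x,\psi_x)$ to $(\zeta,\chi)$, which changes neither $n$ nor $\beta$. Thus $n=0$, $M=2\nabla F$ and $\mathcal Hd_1=-2F+c\psi_y$. By (2.1),
$$\langle\mathcal Hd_1,d_1\rangle=-cP,\qquad\langle\mathcal Hd_1,d_2\rangle=c,\qquad\langle\mathcal Hd_2,d_2\rangle=-\kappa.\tag{4.3}$$
For $d=d_1/P+d_2$ this gives $\langle\mathcal Hd,d\rangle=c/P-\kappa>0$. So $\mathcal H$ has a largest positive eigenvalue, which we call $s_*^2$.

By Lemma 8 and the Fredholm alternative, $1-K(0,s)$ is invertible on every small circle about $s_*$, but not at $s_*$. Fix such a circle. By Lemma 6, for small $k$ the inverses $(1-K(k,s))^{-1}$ exist on it and are uniformly bounded.

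Suppose they existed throughout the enclosed disc for a sequence $k\to0$. The maximum principle would bound them uniformly at $s_*$. Then $1-K(0,s_*)$ would be injective, which is false.

Hence, for all small $k$, the operator $K(k,s_k)$ has a nonzero fixed point for some $s_k$, with $s_k\to s_*$. Lemma 7 completes the proof. ∎

## 5. Proof of Theorem 1

We use an elementary fact.

$(*)$ Suppose a quadratic form has negative index at most one and is negative at $e$. Then it is nonnegative on the orthogonal complement of $e$ with respect to the form, and every null vector in that complement lies in the radical.

For $\sigma\in Z$,
$$q(\sigma)-2\ell(G\sigma)=\int(\sigma-gG\sigma)^2/g\ge0 .$$
So the index of $q$ is at most the Morse index. From the formula for $G\sigma_0$ and (2.1),
$$q(\sigma_0,\sigma)=\int(2\Psi+cy)\sigma,\qquad q(\sigma_0)=-4\int\omega\Psi-cP<-cP.\tag{5.1}$$
In particular the Morse index is at least one. Assume from now on that it equals one.

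For $\sigma\in Z_0$ we have $q(\sigma_0,\sigma)=cI(\sigma)$, so $(*)$ gives
$$q(\sigma)\ge-\frac{c^2I(\sigma)^2}{4\int\omega\Psi+cP}.$$
Once (S) is known, this shows $\kappa<c/P$, and Proposition 4 applies.

Suppose (S) fails. Then some $\sigma\in Z_0\setminus\mathbb R\omega_x$ has $I(\sigma)=q(\sigma)=0$. Since $\int xy\,\omega_x=-P\neq0$, we may also assume $\int xy\,\sigma=0$. By $(*)$, $\sigma$ lies in the radical of $q$. So $\chi=G\sigma\in C^1$ is a nonzero solution of $-\Delta\chi=g\chi$.

*The function $\chi$ has at least three nodal domains in $\Pi$.* In polar coordinates, for large $r$,
$$\chi=\sum_{j\ge1}c_jr^{-j}\sin j\vartheta,\qquad c_j=\frac1{2\pi j}\int\operatorname{Im}(x+iy)^j\,\sigma .$$
Here $c_1=c_2=0$, and some $c_j$ is nonzero by unique continuation. So $\chi$ has alternating signs far out along three rays in $\Pi$.

Also $\int_{\mathbb R}\chi_y(x,0)\,dx=\int_\Pi\sigma=0$, and $\chi_y(\cdot,0)\not\equiv0$ by the expansion. So $\chi$ has opposite signs on two short vertical segments issuing from the axis.

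Compactify $\Pi$ to a closed disc by adding a semicircle at infinity. Among the five rays and segments, four end at boundary points in cyclic order with signs $+,-,+,-$. By the Jordan curve theorem, $\{\chi>0\}$ and $\{\chi<0\}$ cannot both be connected in $\Pi$. This proves the claim.

*Contradiction.* Let $D_1,D_2,D_3$ be distinct nodal domains. The form $\ell$ vanishes on the span of $\chi1_{D_1}$ and $\chi1_{D_2}$. Some nonzero element of this span is $\ell$-orthogonal to $G\sigma_0$. By $(*)$, it is annihilated by $\Delta+g$. It also vanishes on $D_3$, contradicting unique continuation. ∎

## 6. Real bending modes

Consider the following condition.

**(M)** The set $S\cap\Pi$ consists of a nondegenerate maximum point of $\Psi$, with value $t_1$, and nested regular closed streamlines $\{\Psi=t\}$, $t_0<t<t_1$. The product of the period $\tau(t)=\oint|U|^{-1}$ and the circulation $\mathcal C(t)=\oint|U|$ is nonincreasing in $t$.

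**Proposition 9.** Assume (S), (M) and $\kappa\le0$. Then the modes of Proposition 4 have real $\lambda$ for small $k$, and can be normalized to satisfy (1.2).

*Proof. Step 1: $R\ge0$.* Under (M), $A$ is the time average over streamlines. For real $d$, put $\alpha(t)=\int_{\Pi\cap\{\Psi>t\}}d$. The divergence theorem and the coarea formula give
$$\nu=-\alpha/\tau,\qquad\theta=-\alpha'/\tau,\qquad\rho=(f\alpha)'/\tau,\qquad\mathcal C'=-f\tau .$$
So (M) says that $\tau'/\tau^2\le f/\mathcal C$. Also $f(t_0)=0$, and near $t_1$ we have $\alpha^2\lesssim t_1-t\asymp\mathcal C$ and $\tau\asymp1$. Integrating by parts,
$$\int_\Pi(g\nu^2+2\omega\nu\theta)=\int_{t_0}^{t_1}\frac{(f\alpha^2)'}\tau\,dt\le E:=\int_{t_0}^{t_1}\frac{f^2\alpha^2}{\mathcal C}\,dt .$$
Let $h(t)=-\int_{t_0}^tf\alpha/\mathcal C$ for $t>t_0$, and $h=0$ otherwise. Then $\int_\Pi|\nabla h(\Psi)|^2=\int_\Pi\rho\,h(\Psi)=E$. Dirichlet's principle gives $\int_\Pi\rho G\rho\ge2E-E=E$. Hence $R\ge0$.

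*Step 2: simplicity.* Since $\kappa\le0$, we have $q\ge0$ on $Z_0$. If $d$ has $\beta=0$, the Lagrange condition gives $q(\sigma)=\int\sigma G\rho$, so
$$\langle\mathcal Hd,d\rangle=-q(\sigma)-R(d)\le0 .$$
Thus $s_*^2$ is the only positive eigenvalue of $\mathcal H$. It is simple, and its eigenfunction $d_*$ has $\beta\ne0$.

Let $\Xi_*$ be the corresponding fixed point. Suppose there were a Jordan chain, that is, a solution of $(1-K(0,s_*))\Xi=\partial_sK(0,s_*)\Xi_*$. The right side has only a second component, so $\Xi$ still satisfies (3.5). As in Lemma 8, the divergence $d$ of its second component, extended by $W_0$, satisfies
$$d=s_*^{-2}\mathcal Hd-2s_*^{-1}d_* .$$
Pairing with $d_*$ gives a contradiction. So $s_*$ is a characteristic value of $1-K(0,\cdot)$ of algebraic multiplicity one.

The operator Rouché theorem [13] says that the total multiplicity inside a contour is stable under small holomorphic perturbations. So $s_k$ is the only characteristic value of $1-K(k,\cdot)$ near $s_*$. Complex conjugation intertwines $K(k,s)$ and $K(k,\bar s)$, so $s_k$ is real.

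*Step 3: shape.* By Lemma 6, unit fixed points of $K(k,s_k)$ are precompact as $k\to0$, and their limits are nonzero multiples of $\Xi_*$. We may therefore normalize $\beta=-1$ and keep the fixed points bounded.

By (3.4), $|\widehat N|\le C(k+|\xi|)$ for $|\xi|\le1$. So $\lambda^2w=k^2W_kN$ and $\lambda u_3=ik(k^2-\Delta)^{-1}\operatorname{div}N$ are $O(k)$ in $L^2$. By (3.6), $\lambda u$ satisfies (1.2). ∎

**Lemma 10.** Let $\Theta(\mathbf x)$ be the ratio of the supremum to the infimum of $|U|$ along the orbit of $\mathbf x$. Then
$$|\nabla X_t|\le C\Theta^2(1+|t|).$$
If $\omega\Theta^2$ is bounded on $S$, the modes of Lemma 7 lie in $H^1$.

*Proof.* Write a solution of $\dot\xi=\xi\cdot\nabla U$ with $|\xi(0)|=1$ as $\xi=\alpha_1U+\alpha_2\nabla\Psi/|U|^2$. Then $\alpha_2=\xi\cdot\nabla\Psi$ is constant, and $|\dot\alpha_1|\le C|\alpha_2|/|U|^2$. This gives the bound.

Now $n=\lambda\int_0^\infty e^{-\lambda t}h\circ X_{-t}\,dt$ with $h=\chi+w\cdot\nabla\Psi\in H^1(B)$. If $\omega\Theta^2$ is bounded, then $\|\omega\nabla(h\circ X_{-t})\|_{L^2}\le C(1+t)$. Hence $\nabla(\omega n)\in L^2$. So $m\in L^2$ and $\nabla\phi=v-m\in L^2$. ∎

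Note that $\Theta$ is bounded near a nondegenerate extremum of $\Psi$.

## 7. Proof of Theorem 2(a)

Let $j_1$ be the first positive zero of the Bessel function $J_1$. The dipole of radius one has $f(t)=j_1^2t_+$ and
$$\Psi=C_1J_1(j_1r)\sin\vartheta\ \ (r<1),\qquad\psi=\frac{c\sin\vartheta}r\ \ (r>1),\qquad C_1=\frac{-2c}{j_1J_0(j_1)}>0 .$$

**Morse index.** In the sector $\sin l\vartheta$, $l\ge1$, the equation $-\Delta\chi=\mu^21_{r<1}\chi$ with $\mu>0$ has a nonzero decaying solution exactly when
$$\mu J_l'(\mu)+lJ_l(\mu)=\mu J_{l-1}(\mu)=0 .$$
The only such $\mu<j_1$ is the first zero of $J_0$. So the Morse index is one, and (S) holds by Section 5.

**Sign of $\kappa$.** Here $q(\omega,\sigma)=-cI(\sigma)$. By (5.1), the function $\tilde\sigma=\sigma_0+\omega$ satisfies $q(\tilde\sigma,\sigma)=2\int\Psi\sigma$. Thus $\tilde\sigma$ is $q$-orthogonal to $Z_0$ but does not lie in the radical. Moreover,
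$$q(\tilde\sigma)=2j_1^2\int_S(\Psi^2+\Psi\,\mathbf x\cdot\nabla\Psi)=0 .$$
By $(*)$, $Z_0$ contains no negative vector. So $\kappa\le0$.

**Condition (M).** Along a streamline, $\varrho=r^2/2$ satisfies $\dot\varrho=\partial_\vartheta\Psi$. Hence
$$\tfrac12\dot\varrho^2+V(\varrho)=-\tfrac12\Psi^2,\qquad V(\varrho)=-\tfrac12C_1^2J_1(j_1\sqrt{2\varrho})^2,\qquad 0<\varrho<\tfrac12 .$$
Schaaf's theorem [25] concerns a potential well whose only critical point is a nondegenerate minimum. It states that the period increases with the energy provided that

- $5(V''')^2>3V''V''''$ wherever $V''>0$, and
- $V'V'''<0$ wherever $V''=0$.

Our $V$ is entire of order $1/2$ and has only real zeros. By Laguerre's theorem, the same holds for its derivatives. The Hadamard product gives $(h'/h)'<0$, that is $hh''<(h')^2$, wherever $h\ne0$, for $h=V,V',V''$.

The case $h=V$ shows that $V'$ has exactly one zero in $(0,\frac12)$, and that it is simple. The other two cases give Schaaf's conditions. So $\tau$ decreases in $t$. The circulation $\mathcal C$ also decreases, and (M) holds.

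**Regularity.** The stagnation points in $\overline S$ are the two centres and two nondegenerate saddles $(\pm1,0)$, at which $\Psi=0$. Hence $|U|^2\gtrsim|\Psi|$ away from the centres, and $\omega\Theta^2$ is bounded. Proposition 9 and Lemma 10 apply.

**Growth rate.** We have $P=2\pi c$, $\int_{r<1}\psi_y=\pi c$ and $\int_{r>1}\psi_y^2=\pi c^2/2$. In (4.3) we may therefore take
$$d_1=2\cdot1_{r<1},\qquad d_2=\frac{2}{\pi c^2}\psi_y1_{r>1}.$$
These functions are orthogonal. After normalizing them and using $\kappa\le0$, the compression of $\mathcal H$ to their span is at least
$$c^2\begin{pmatrix}-1/2&8^{-1/2}\\8^{-1/2}&0\end{pmatrix}.$$
The largest eigenvalue of this matrix is $c^2(\sqrt3-1)/4$. ∎

## 8. Proof of Theorem 2(b)

Rescale so that $a=\Gamma=1$. Let $D$ be the unit disc about $(0,b/2)$. Constants in this section depend only on $\Lambda$.

For odd $\sigma$, write $\sigma^+=\sigma1_\Pi$. In $\Pi$ we have $G\sigma=G\sigma^++\tilde G\sigma^+$, where $\tilde G$ has kernel $\frac1{2\pi}\log|(x-x',y+y')|$. On $D\times D$, the derivatives of this kernel of order $j\ge1$ are $O(b^{-j})$. The function $\varphi=\partial_y\tilde G\omega^+$ satisfies, on $D$,
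$$\varphi=O(b^{-1}),\qquad\nabla\varphi=O(b^{-2}),\qquad\varphi_y=-\frac1{2\pi b^2}+O(b^{-3}).$$

**Step 1: radial limits.** From $\int_\Pi\omega\Psi_y=0$ we get $c=\int\omega^+\varphi=O(b^{-1})$. The Biot–Savart bound gives
$$\|\omega\|_\infty\le\|\nabla\omega\|_\infty\le\Lambda\sup_D|U|\le C(1+\|\omega\|_\infty^{1/2}).$$
So $\omega$ is uniformly Lipschitz.

Take any sequence of pairs with $b\to\infty$. Translate $D$ to the origin and subtract constants from $\Psi$. Along a subsequence,
$$\omega^+\to\omega_*\text{ uniformly},\qquad\Psi\to\Psi_*=G\omega_*\text{ in }C^2_{\rm loc},\qquad g1_\Pi\overset*\rightharpoonup g_* .$$
In the limit, $\nabla\omega_*=g_*\nabla\Psi_*$, and $\omega_*=f_*(\Psi_*)$ with $f_*$ Lipschitz and nondecreasing.

By the moving-plane theorem [10, Chapter 4], a logarithmic potential solving such an equation, with compactly supported $\omega_*\geq0$ of positive mass, is radially decreasing about some point $\mathbf x_*$. Hence $\omega_*(\mathbf x_*)>0$, and $u_*(r):=-\Psi_*'(r)>0$ for $r=|\mathbf x-\mathbf x_*|>0$.

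It follows that, for large $b$, the only critical point of $\Psi$ in $\overline D$ is a nondegenerate maximum. In particular, $\Theta$ is bounded on $\overline S$.

**Step 2: condition (S).** We claim that, for large $b$,
$$q(\sigma)\ge C^{-1}\|\sigma\|_Z^2\quad\text{on }Z_1=\Big\{\sigma\in Z_0:\int\mathbf x\,\sigma^+=0\Big\}.\tag{8.1}$$
Since $Z_0\cap\ker I=Z_1\oplus\mathbb R\omega_x$, this implies (S).

If the claim fails, there is a sequence as in Step 1 with $\sigma\in Z_1$, $\int(\sigma^+)^2/g=1$ and $\limsup q(\sigma)\le0$. Pass to a weak $L^2$ limit $\sigma_*$ of $\sigma^+$. It has zero first moments. It is orthogonal to all functions of $\Psi_*$, so its circular means vanish.

Put $\chi=G\sigma_*$ and $E=\int\sigma_*\chi=\int|\nabla\chi|^2$. The contribution of $\tilde G$ to $q(\sigma)$ tends to zero because $\int\sigma^+=0$. So $E\ge1$. By Cauchy–Schwarz,
$$E\le E^2=\lim\Big(\int\sigma^+\chi\Big)^2\le\int g_*\chi^2 .$$
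On the other hand, $-u_*''-u_*'/r+u_*/r^2=g_*u_*$. Writing $\chi=\sum_{l\ne0}\chi_l(r)e^{il\vartheta}$, we get
$$\int|\nabla\chi|^2-g_*\chi^2=2\pi\sum_{l\ne0}\int_0^\infty\Big(u_*^2\big|(\chi_l/u_*)'\big|^2+\frac{l^2-1}{r^2}|\chi_l|^2\Big)r\,dr .$$
So $\chi$ is a directional derivative of $\Psi_*$, and $\sigma_*$ is the same derivative of $\omega_*$. Its first moments vanish, so $\sigma_*=0$. This contradicts $E\ge1$.

**Step 3: the value of $\kappa$.** Let $\sigma_1=-\frac12\operatorname{sgn}(y)\omega_y\in Z_0$, so that $I(\sigma_1)=1$. In $\Pi$,
$$G\sigma_1=-\tfrac12\Psi_y-\tfrac c2+\varphi.\tag{8.2}$$
Hence, for $\sigma\in Z_0$,
$$q(\sigma_1,\sigma)=-2\int\sigma^+\varphi=O(b^{-2})\|\sigma\|_Z .$$
In particular $q(\sigma_1)=-\int\omega^+\varphi_y$. Minimizing over $\sigma_1+Z_1$ and using (8.1),
$$-\kappa=q(\sigma_1)+O(b^{-4})=\frac1{2\pi b^2}+O(b^{-3})>0.\tag{8.3}$$

**Step 4: condition (M).** We have
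$$(\tau\mathcal C)'=\tau'\mathcal C-f\tau^2,\qquad\tau'=\oint|U|^{-1}\operatorname{div}\frac{\nabla\Psi}{|\nabla\Psi|^2}.$$
We argue along a sequence as in Step 1. Fix a small $\epsilon>0$.

In a small fixed neighbourhood of $\mathbf x_*$, eventually $\nabla^2\Psi=-\frac12\omega_*(\mathbf x_*)\,\mathrm{Id}+O(\epsilon)$. The divergence above is then $O(\epsilon)|U|^{-2}$. So $\tau'\mathcal C=O(\epsilon)\tau^2$, and $(\tau\mathcal C)'<0$ on streamlines in that neighbourhood.

On the remaining streamlines, $C^2$ convergence shows that $(\tau\mathcal C)'$ converges uniformly to its radial value. In the radial case $\tau\mathcal C=(2\pi r)^2$, whose $t$-derivative is $-8\pi^2r/u_*<0$.

Thus (M) holds for large $b$. Propositions 4 and 9 and Lemma 10 give every assertion except (1.3).

**Step 5: the growth law.** At distance $r\in(2,b/2)$ from the centre of $D$,
$$\psi_y=-\frac{\sin\vartheta}{2\pi r}+O(r^{-2}+b^{-1}).$$
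The function $\psi_y$ is bounded for $r\le2$. At distance at least $b/2$ from both centres it is $O(b/r^2)$. Hence
$$\|\psi_y\|_{L^2}^2=\frac1{2\pi}\log b+O(1).\tag{8.4}$$

For the lower bound, let $d=\psi_y$ outside $D$ and its mirror image, and $d=0$ inside them. Then $\nu=\theta=0$, and (4.2) equals $-\kappa\|d\|^4$. So $s_*^2\ge-\kappa(\|\psi_y\|^2-C)$.

For the upper bound, let $d$ be real with $\|d\|=1$. Computing $\nu$ on $D$ gives $\|\rho\|\le C$ and $\int\rho^+=0$. Hence $I(\rho)=O(1)$. By (8.2) and (2.2), $\int\rho G\sigma_1=O(b^{-2})$. In Lemma 5, use the competitor $\mu\sigma_1$ with $\mu=p-I(\rho)$. Since $R\ge0$,
$$\langle\mathcal Hd,d\rangle\le\mu^2q(\sigma_1)+Cb^{-2}|\mu|,\qquad|\mu|\le\|\psi_y\|+C .$$
By (8.3) and (8.4), both bounds equal $(1+o(1))\log b/(4\pi^2b^2)$. This proves (1.3). ∎

## 9. Proof of Theorem 3

Now $\omega\in C_c^\infty$. Write $[u,u']=u\cdot\nabla u'-u'\cdot\nabla u$, and regard $U$ as a three-dimensional field. The linearized vorticity equation is
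$$\partial_t\varpi+[U,\varpi]=[\omega e_3,u],\qquad\varpi=\operatorname{curl}u.\tag{9.1}$$
For $k\in\mathbb R$ and integers $l\ge0$, let $Y^l_k$ be the space of divergence-free fields $\varpi(\mathbf x)e^{ikz}$ such that $\varpi\in H^l$ is supported in $\overline S$ and has parities (odd, even, odd). The Biot–Savart law maps $Y^l_k$ into $H^{l+1}$. This includes $k=0$, where $\varpi$ has mean zero. So the right side of (9.1) is a compact operator on $Y^l_k$.

**Semigroup bounds.** By Lemma 10, $\nabla X_t$ grows at most linearly on $\overline S$. Differentiating the flow equation and using Duhamel's formula, all higher derivatives grow at most polynomially there. So the transport group grows at most polynomially on each $Y^l_k$.

An eigenfunction of (9.1) in $Y_k^0$ with $\operatorname{Re}\lambda>0$ satisfies $\varpi=(\lambda+[U,\cdot])^{-1}[\omega e_3,u]$. By iteration it is smooth. The energy identity then gives $\operatorname{Re}\lambda\le\|\nabla U\|_\infty$.

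Let $\gamma(k)=\gamma(-k)$ be the supremum of $0$ and the real parts of these eigenvalues. A compact perturbation of a generator does not change the essential growth bound [9, Chapter IV]. Hence $\gamma(k)$ is attained when it is positive. Moreover, for every $\epsilon>0$, the semigroup of (9.1) on $Y^l_k$ is $O(e^{(\gamma(k)+\epsilon)t})$.

**Planar modes do not grow.** Let $k=0$ and $\operatorname{Re}\lambda>0$. Then $(\lambda+U\cdot\nabla)u_3=0$, so $u_3=0$. The vertical vorticity $\zeta$ satisfies $(\lambda+T)\zeta=gT\chi$ with $\chi=G\zeta$. So $\zeta=g(\chi-n)$ with $n=A_\lambda\chi$.

Thus $\zeta$ lies in the complexification of $Z_0$, and $I(\zeta)=0$ by (3.3) with $w=0$. Moreover,
$$\lambda\,q(\zeta,\bar\zeta)=-\int g\,\bar n\,Tn\in i\mathbb R .$$
Since $q(\zeta,\bar\zeta)$ is real, it vanishes. By (S), $\zeta$ is a multiple of the stationary solution $\omega_x$, so $\zeta=0$. Hence $\gamma(0)=0$.

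**Choice of a mode.** By Theorem 2, $\gamma(2\pi/L)>0$. Since $\gamma$ is bounded, $\gamma(k)/k$ has a largest maximizer $k_1$ among the positive multiples of $2\pi/L$. With $\gamma_1=\gamma(k_1)>0$, we then have
$$\gamma(j'k_1)<j\gamma_1\qquad\text{for all integers }j\ge2,\ |j'|\le j.\tag{9.2}$$
Let $u^{(1)}(t)$ be the real part of a mode with wavenumber $k_1$ and $\operatorname{Re}\lambda=\gamma_1$. Set $u^0=u^{(1)}(0)$.

**Grenier's expansion.** For $j\ge2$, let $\varpi^{(j)}=\operatorname{curl}u^{(j)}$ solve (9.1) with zero data and the additional source
$$-\sum_{i=1}^{j-1}[u^{(i)},\varpi^{(j-i)}].$$
This source is divergence-free, has the required parities, and is supported over $\overline S$. It contains only wavenumbers $j'k_1$ with $|j'|\le j$. By (9.2) and induction,
$$\|u^{(j)}(t)\|_{H^l}\le C_{j,l}e^{j\gamma_1t}.$$

Put $\epsilon(t)=\delta e^{\gamma_1t}$ and $u^{\rm app}=\sum_{j\le j_0}\delta^ju^{(j)}$. While $\epsilon\le1$, the field $U+u^{\rm app}$ solves the Euler equations up to an error $O(\epsilon^{j_0+1})$ in $H^3$.

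Write the exact solution as $U+u^{\rm app}+\tilde u$. It stays smooth as long as $\|\tilde u\|_{H^3}$ is bounded. While $\|u^{\rm app}\|_{H^4}\le1$ and $\|\tilde u\|_{H^3}\le1$, the standard energy estimate [22] gives
$$\frac d{dt}\|\tilde u\|_{H^3}\le C_0\|\tilde u\|_{H^3}+C_{j_0}\epsilon^{j_0+1},\qquad\tilde u(0)=0,$$
with $C_0$ independent of $j_0$.

Choose $j_0$ with $(j_0+1)\gamma_1>C_0$. Then $\|\tilde u\|_{H^3}\le C\epsilon^{j_0+1}$ until the time $T_\delta$ at which $\epsilon$ reaches a small constant $\epsilon_1$ independent of $\delta$.

At that time the solution equals $U+\delta u^{(1)}+O(\epsilon_1^2)$ in $L^2$. The term $\delta u^{(1)}$ has zero mean in $z$, and its norm is a fixed positive multiple of $\epsilon_1$. Taking $\epsilon_1$ small proves the theorem. ∎
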